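\documentclass[11pt,b5paper,notitlepage]{article}
\usepackage[b5paper,margin={0.5in,0.65in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,palatino}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{rem}[df]{Remark}
\newtheorem{cv}[df]{Convention}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{co}[df]{Corollary}
\newtheorem{lm}[df]{Lemma}

\newcommand{\mc}{\mathcal}
\newcommand{\fk}{\mathfrak}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Mbb}{\mathbb M}
\newcommand{\Ebb}{\mathbb E}
\newcommand{\Sbb}{\mathbb S}
\newcommand{\Dom}{\mathscr D}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\idt}{\mathbf 1}
\newcommand{\im}{\mathbf i}
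\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Wightman Fields and Energy Bounds for Conformally Covariant Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\sloppy
\setcounter{section}{-1}
\maketitle

\begin{abstract}
Let $\mc A$ be a conformally covariant local net of von Neumann algebras with positive energy, either in spacetime dimension $d\geq3$ or on the circle, where only M\"obius covariance is required. We prove that $\mc A$ is generated by Wightman fields. We assume no stress tensor, no phase space condition, and no discreteness of the spectrum. More precisely:
\begin{enumerate}
\item Each vector of scaling dimension at most $h$ determines a pointlike field. Its matrix elements between states of energy at most $E$ are $O(E^{h+\eps})$, with a constant independent of the net.
\item Each bounded local operator has a short distance expansion in these fields, to all orders.
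\item The smeared fields satisfy the Wightman axioms and generate $\mc A$. They act with the same bounds in every positive energy representation.
\end{enumerate}
In dimension two we obtain the statements about the vacuum representation, with constants depending on the net, when there is a stress tensor and the conformal Hamiltonian has compact resolvent.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider two problems on the passage from a net of von Neumann algebras with conformal symmetry to a Wightman theory:
\begin{itemize}
\item (Existence) Does every state of bounded scaling dimension come from a pointlike field, and do these fields generate the net?
\item (Regularity) Do these fields satisfy polynomial energy bounds, so that they can be multiplied on a common domain?
\end{itemize}
On the circle and in every dimension $d\geq3$, we show that the axioms alone imply a positive answer to both.

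\subsection{Fields and nets}

\subsubsection{From fields to nets}

Carpi-Kawahigashi-Longo-Weiner \cite{CKLW18} construct a conformal net from a unitary vertex operator algebra (VOA) under two analytic hypotheses, energy bounds and strong locality. Gui \cite{Gui25} proves that the extensions of a large class of unitary strongly rational VOAs are strongly local, that their unitary modules are strongly integrable, and that the resulting nets are the ones predicted by $C^*$-Frobenius algebras. The preprint \cite{OAI26} treats all simple unitary strongly rational VOAs. In these works the fields are given. It remains to ask whether nets which are given abstractly have fields at all.

\subsubsection{From nets to fields}

Fredenhagen-Hertel \cite{FrH81} characterized the energy-bounded pointlike fields associated to a net on Minkowski space. Their result does not say that nontrivial ones exist. Bostelmann \cite{Bos05} describes these fields under a microscopic phase space condition, which essentially postulates a short distance expansion of local operators.

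For M\"obius covariant nets on the circle, Fredenhagen-J\"or\ss\ \cite{FJ96} attached closed local operators to each quasi-primary vector; see also \cite{Jor96} on $N$-point functions. Whether these operators have a common invariant domain was left open. For diffeomorphism covariant nets, \cite[Conj. 9.4]{CKLW18} predicted that every net comes from an energy-bounded strongly local VOA. Henriques-Tener have recently proved this conjecture \cite{HT25,HT26a,HT26b}, and theirs is the closest earlier result to ours.

Their proof uses the semigroup of annuli, that is, the complexified Virasoro symmetry. This symmetry is absent for general M\"obius covariant nets and in dimension $d\geq3$. To our knowledge, energy-bounded fields had not been derived from the axioms in either setting, nor for general non-chiral nets with a stress tensor in dimension two.

\subsection{Main results}

\subsubsection{The state-field correspondence}

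We refer to the circle as the case $d=1$. Precise definitions are in Sec. \ref{sec:pre}. Let $\mc H_0$ be the vacuum Hilbert space, $\Omega$ the vacuum vector, and $H$ the conformal Hamiltonian. Put
\begin{align*}
Q_E=\idt_{[0,E]}(H)\qquad \Pi_N=\idt_{[0,N)}(H)\qquad V=\bigcup_{h\geq0}Q_h\mc H_0
\end{align*}
Let $O_r$ be the double cone of radius $r$ at the origin, and let $\Delta$ be the modular operator of $(\mc A(O_1),\Omega)$. For $x\in\mc A(O_1)$ we write $\sigma(x)=\Delta^{1/4}x\Omega$, and $x_\lambda\in\mc A(O_\lambda)$ denotes the dilate of $x$.

\begin{thm}[\textbf{Main Theorem}]\label{main}
Let $\mc A$ be a conformally covariant net with $d=1$ or $d\geq3$. There is an injective linear map $v\mapsto\phi(v)$ from $V$ to the sesquilinear forms on $\mc H_0^\infty=\bigcap_k\Dom(H^k)$, with $\phi(\Omega)=1$, having the following properties.
\begin{enumerate}[label=(\alph*)]
\item (Energy bounds) For $v\in Q_h\mc H_0$, $\eps>0$ and $E\geq1$,
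\begin{align*}
\Vert Q_E\phi(v)Q_E\Vert\leq C(d,h,\eps)\,E^{h+\eps}\Vert v\Vert
\end{align*}
\item (Short distance expansion) For $x\in\mc A(O_1)$, $0<\lambda\leq1$, $N,\eps>0$ and $E\geq1$,
\begin{align*}
\big\Vert Q_E\big(x_\lambda-\phi(\lambda^H\Pi_N\sigma(x))\big)Q_E\big\Vert\leq C(d,N,\eps)\,(\lambda E)^NE^\eps\Vert x\Vert
\end{align*}
\item (Wightman axioms) For each Schwartz function $f$ on Minkowski space with values in some $Q_h\mc H_0$, the form
\begin{align*}
\phi(f)=\int U(a)\phi(f(a))U(a)^*\,da
\end{align*}
is an operator preserving $\mc H_0^\infty$. These fields are tempered, mutually local, closed under adjoints, and conformally covariant. Each $\phi(v)$ belongs to a finite Lorentz multiplet, and $\Omega$ is cyclic.
\item (Generation) For each bounded double cone $O$, the closures of the $\phi(f)$ with $\supp f\subset O$ are affiliated with $\mc A(O)$ and generate it.
\item (Strong integrability) In each positive energy representation $\pi$ there are forms $\phi^\pi(v)$ satisfying (a) and (b) with the same constants, and $\pi\big(\overline{\phi(f)}\big)=\overline{\phi^\pi(f)}$ for compactly supported $f$.
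\end{enumerate}
\end{thm}

\begin{thm}\label{main2}
Let $d=2$. Suppose that $\mc A$ has a stress tensor (Def. \ref{df:stress}) and that $H$ has compact resolvent. Then a map $\phi$ with the properties (a)--(d) exists, with constants depending on $\mc A$.
\end{thm}

The exponent $h$ in (a) cannot be lowered. For example, if $d=1$ and $v\neq0$ is quasi-primary of weight $h\geq1$, the two-point function shows that $\Vert Q_E\phi(v)\Omega\Vert$ is of order $E^h$.

\subsubsection{Consequences}

\begin{co}[$=$ Cor. \ref{co:va}]
Every M\"obius covariant net on $\Sbb^1$ with finite-dimensional $L_0$-eigenspaces is generated by an energy-bounded, strongly local, unitary M\"obius vertex algebra.
\end{co}

\begin{co}[$=$ Cor. \ref{co:ope}]
If $d\neq2$, the structure constants $\bk{v_3|\phi(v_1)v_2}$ of unit vectors of dimension at most $h$ are bounded by a constant depending only on $d$ and $h$.
\end{co}

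The construction is also compatible with extensions of nets, of finite or infinite index (Cor. \ref{co:ext}).

\subsection{Idea of the proof}

The Reeh-Schlieder theorem says that every vector can be approximated by vectors $u\Omega$ with $u$ localized away from the origin. Our main task is to make this quantitative (Thm. \ref{thm:RS}). By duality, we must show that a local projection $p$ which is very unlikely in the vacuum is also unlikely in every state of moderate energy.

Two consequences of the positivity of energy give this. First, analytic continuation shows that if $p$ occurs at one place, then a slightly larger event occurs at all nearby places. Thus a certain spatial average is close to $1$. Second, spatial averages have very small double commutators with the energy. This prevents them from differing much from their vacuum value in low energy states. The second step needs at least two space dimensions, or chirality, which is why $d=2$ is treated separately.

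Several tools are borrowed. The first step is a quantitative form of Borchers' argument on projections \cite{Bor67}. The use of locality and positive energy to bound spatial averages goes back to Buchholz \cite{Buc90}; see also \cite{Dyb08}. Lem. \ref{lm:tunnel} uses the IMS localization formula from the theory of Schr\"odinger operators \cite{CFKS87}. The relation between dilations and $H$ in Lem. \ref{lm:sigma}-(b) is due to Buchholz-D'Antoni-Longo \cite{BDL07}. The passage from forms to affiliated operators follows \cite{FrH81}.

\subsection{Structure of the article}

Sec. \ref{sec:pre} fixes the setting. Sec. \ref{sec:short} shows that low energy states are close to the vacuum on small regions. Sec. \ref{sec:rare} proves the estimate on projections and is the core of the paper. Sec. \ref{sec:RS} deduces the quantitative Reeh-Schlieder theorem. Sec. \ref{sec:fields} constructs the fields and proves Thm. \ref{main} and \ref{main2}. Sec. \ref{sec:app} gives the applications.

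\section{Conformally covariant nets}\label{sec:pre}

\subsection{Preliminaries}

If $d\geq2$, let $\Mbb$ be $d$-dimensional Minkowski space, conformally embedded in the cylinder $\Ebb=\Rbb\times\Sbb^{d-1}$. Let $G$ be the connected group of conformal transformations of $\Ebb$ with Lie algebra $\fk g=\fk{so}(d,2)$. Put $m=d-1$, let $\Sigma\simeq\Rbb^m$ be the time-zero hyperplane, and let $O_r=\{|a^0|+|\vec a|<r\}$.

If $d=1$, let $\Mbb=\Sigma=\Rbb$, $m=1$, $\Ebb=\Sbb^1$, $G=\mathrm{PSU}(1,1)$ and $O_r=(-r,r)$. In this case ``spacelike separated'' means disjoint.

A \textbf{double cone} is an image of $O_1$ under $G$. Its causal complement $O'$ in $\Ebb$ is again a double cone. The closure of $\Sigma$ in $\Ebb$ is a sphere $\Sbb^m$, on which $\Sigma$ is a stereographic chart.

\begin{df}
A \textbf{conformally covariant net} assigns to each double cone $O$ a von Neumann algebra $\mc A(O)$ on $\mc H_0$, subject to the following conditions.
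\begin{itemize}
\item The assignment preserves inclusions, and the algebras of spacelike separated double cones commute.
\item There is a strongly continuous unitary representation $U$ of $G$ such that $\alpha_g=\mathrm{Ad}\,U(g)$ maps $\mc A(O)$ onto $\mc A(gO)$.
\item The generator $H$ of the time translations of $\Ebb$ (the rotations, if $d=1$) is positive.
\item The invariant vectors are the multiples of a unit vector $\Omega$, which is cyclic for the net. We write $\omega=\bk{\Omega|\cdot\,\Omega}$.
\end{itemize}
A \textbf{positive energy representation} $\pi$ on $\mc H$ is a compatible family of normal unital representations of the $\mc A(O)$, covariant under a strongly continuous unitary representation of the universal cover of $G$ for which $H\geq0$.
\end{df}

\begin{cv}
We fix a positive energy representation $\pi$ on $\mc H$, possibly the vacuum one. We write $x$ for $\pi(x)$, and use the symbols $U,H,Q_E$ on both $\mc H_0$ and $\mc H$. Inner products are linear in the second variable. If $d\neq2$, the positive constants $C,c$ depend only on $d$ and on fixed exponents such as $k,N,\eps$. They never depend on $\mc A$ or $\pi$.
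\end{cv}

Any two bounded double cones of $\Mbb$ lie in a common $O_r$. Hence locality holds for them in $\pi$.

\subsection{The generators}

We identify elements of $\fk g$ with their self-adjoint generators. Let $P$ generate the time translations of $\Mbb$, and let $P_1,\dots,P_m$ generate the translations along $\Sigma$. If $d=1$, then $P=P_1$. Write $U(\delta_\lambda)=\lambda^{\im D}$ for the dilations, and put $K=2H-P$.

The element $H$ is an interior point of the convex cone generated by its conjugates, and the closure of this cone contains $P\pm P_j$. Therefore $P\pm P_j\geq0$, and $\fk g$ has a fixed basis $(Z_i)$ with
\begin{align}\label{eq:cone}
0\leq Z_i\leq2H
\end{align}
in every positive energy representation. In particular $\ker H=\Cbb\Omega$ on $\mc H_0$. The eigenvalues of $\ad H$ on $\fk g_\Cbb$ are $0,\pm1$. Together with \eqref{eq:cone}, this gives
\begin{align}\label{eq:band}
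ZQ_E\mc H\subset Q_{E+1}\mc H\qquad\Vert ZQ_E\Vert\leq C(E+1)
\end{align}
for $Z$ in a bounded subset of $\fk g$. Put $\Vert\xi\Vert_s=\Vert(1+H)^s\xi\Vert$. Then a product of $k$ generators is bounded by $C\Vert\cdot\Vert_k$, and $\mc H^\infty=\bigcap_k\Dom(H^k)$ is the space of smooth vectors.

\subsection{Modular theory}

We use two standard theorems \cite{BGL93,GF93}. By the \textbf{Reeh-Schlieder theorem}, $\Omega$ is cyclic and separating for every $\mc A(O)$. By the \textbf{Bisognano-Wichmann theorem}, the modular operator of $\mc M=\mc A(O_1)$ is
\begin{align*}
\Delta=e^{-\pi(P-K)}
\end{align*}
Let $J$ be the modular conjugation. The map $\sigma(x)=\Delta^{1/4}x\Omega$ has dense range and satisfies
\begin{align*}
\Vert\sigma(x)\Vert^2\leq\Vert x\Omega\Vert\,\Vert x^*\Omega\Vert\qquad\sigma(x^*)=J\sigma(x)
\end{align*}
We write $x_\lambda=\alpha_{\delta_\lambda}(x)$.

An operator $x$ is \textbf{smooth} if $g\mapsto\alpha_g(x)$ is smooth in norm. Let $\mc M^\infty$ be the set of smooth elements of $\bigcup_{r<1}\mc A(O_r)$. By dilating slightly and mollifying over $G$, each $x\in\mc M$ is the strong-$*$ limit of a bounded sequence in $\mc M^\infty$. So $\sigma(\mc M^\infty)$ is dense.

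Define the automorphism $\kappa=\exp\big(-\frac\pi4\ad(P-K)\big)$ of $\fk g_\Cbb$. For $B=(P-K)/2$ we have $[B,D]=\im H$ and $[B,H]=\im D$. Hence
\begin{align}\label{eq:cayley}
\kappa(\im D)=H
\end{align}

\begin{lm}\label{lm:sigma}
The following are true.
\begin{enumerate}[label=(\alph*)]
\item $\bk{w|\sigma([Z,x])}=\bk{\kappa(Z)^*w|\sigma(x)}$ for $x\in\mc M^\infty$, $Z\in\fk g$, $w\in V$.
\item $\sigma(x_\lambda)=\lambda^H\sigma(x)$ for $x\in\mc M$, $0<\lambda\leq1$. In particular, $J$ commutes with $H$.
\item $x_\lambda\to\omega(x)1$ $\sigma$-weakly as $\lambda\to0$, for $x\in\mc M$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) We may assume $\Delta^{\im t}Z\Delta^{-\im t}=e^{2\pi jt}Z$ with $j\in\{0,\pm1\}$. Then
\begin{align*}
\bk{w|\Delta^{\im t}[Z,x]\Omega}=e^{2\pi jt}\bk{Zw|\Delta^{\im t}x\Omega}
\end{align*}
Since $x$ and $[Z,x]$ lie in $\mc M$, both sides continue analytically to $t=-\im/4$.

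(b) Let $x\in\mc M^\infty$. By (a) and \eqref{eq:cayley}, $y(\lambda)=Q_E\sigma(x_\lambda)$ solves $\lambda y'=Hy$ for every $E$. The general case follows by approximation.

(c) For $u_1,u_2\in\mc M'$, part (b) gives
\begin{align*}
\bk{u_1\Omega|x_\lambda u_2\Omega}=\bk{\Delta^{-1/4}u_2^*u_1\Omega|\lambda^H\sigma(x)}\longrightarrow\bk{u_1\Omega|u_2\Omega}\,\omega(x)
\end{align*}
The family $x_\lambda$ is bounded and $\mc M'\Omega$ is dense.
\end{proof}

\section{Low energy states at short distances}\label{sec:short}

\begin{lm}\label{lm:pos}
Let $Z\geq0$ be self-adjoint. Let $X$ be a bounded self-adjoint operator which preserves $\Dom(Z)$ and has bounded commutator with $Z$. For every unit vector $\xi\in\Dom(Z)$ and every $s>0$,
\begin{align*}
|\bk{\xi|[Z,X]\xi}|\leq s^{-1}\bk{\xi|Z\xi}+\tfrac s2\Vert[X,[X,Z]]\Vert
\end{align*}
\end{lm}

\begin{proof}
By Taylor's formula, $0\leq e^{\pm\im sX}Ze^{\mp\im sX}=Z\pm\im s[X,Z]+R_\pm$, where $\Vert R_\pm\Vert\leq\frac{s^2}2\Vert[X,[X,Z]]\Vert$.
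\end{proof}

\begin{pp}\label{pp:short}
Let $d\neq2$. For $x\in\mc A(O_\lambda)$ and $E\geq1$,
\begin{align*}
\Vert Q_E(x-\omega(x))Q_E\Vert\leq C\lambda^{1/6}E\Vert x\Vert
\end{align*}
\end{pp}

\begin{proof}
We may assume that $x=x^*$, that $\Vert x\Vert\leq1$, and that $\lambda$ is small. Put $r=\lambda^{1/3}$.

Step 1. Each $g\in G$ near the identity is uniquely $\tau_bs$, where $\tau_b$ is the translation by $b\in\Mbb$ and $s$ fixes the origin. In this chart, let $F$ be a probability density which is a product of rescaled bump functions centered at the identity. We take width $\lambda$ in the time coordinate of $b$ if $d\geq3$, and width $r$ in all other coordinates. If $d=1$, all widths are $r$. Put $X=\int F(g)\alpha_g(x)$.

Integration by parts gives $[Z_i,X]=\int F_i(g)\alpha_g(x)$ with $\supp F_i\subset\supp F$. Here $\Vert F_i\Vert_{L^1}\leq C/\lambda$ if $d\geq3$, and $\Vert F_i\Vert_{L^1}\leq C/r$ if $d=1$.

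For $g\in\supp F$, the operator $\alpha_g(x)$ is localized within distance $C\lambda$ of $b$. So $\alpha_g(x)$ and $\alpha_{g'}(x)$ commute unless the $\Sigma$-components of $b$ and $b'$ are within $C\lambda$ of each other. For fixed $g'$, this has $F$-probability at most $C(\lambda/r)^m$. As $m\geq2$ when $d\geq3$, we obtain in both cases
\begin{align}\label{eq:double}
\Vert[X,[X,Z_i]]\Vert\leq C\lambda r^{-2}=C\lambda^{1/3}
\end{align}

Step 2. Let $\xi\in Q_E\mc H$ be a unit vector, and put $\xi_t=U(\delta_t)^*\xi$ for $\frac12\leq t\leq1$. By \eqref{eq:band}, $\Vert\xi_t\Vert_1\leq CE$. Since $F$ is supported within $Cr$ of the identity,
\begin{align*}
|\bk{\xi_t|(X-x)\xi_t}|\leq CrE
\end{align*}
Expand $D$ in the basis $(Z_i)$ and apply Lem. \ref{lm:pos} with $s=\lambda^{-1/6}$. By \eqref{eq:cone} and \eqref{eq:double},
\begin{align*}
\big|t\partial_t\bk{\xi_t|X\xi_t}\big|=|\bk{\xi_t|[D,X]\xi_t}|\leq C\lambda^{1/6}E
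\end{align*}
These two estimates give $\Vert Q_E(x-x_{1/2})Q_E\Vert\leq C\lambda^{1/6}E$.

Step 3. Apply Step 2 to $x_{2^{-j}}\in\mc A(O_{2^{-j}\lambda})$ and sum over $j\geq0$. The series converges, and $x_{2^{-j}}\to\omega(x)1$ weakly on $\mc H$ by Lem. \ref{lm:sigma}-(c) and the normality of $\pi$.
\end{proof}

\begin{rem}
For $d=2$, the argument gives only $C/r$ in \eqref{eq:double}, which is not small.
\end{rem}

\section{Projections with small vacuum expectation}\label{sec:rare}

\subsection{Condition R}

\begin{df}
We say that $\pi$ satisfies \textbf{Condition R} if for all $\eps,N,L_0>0$ there is $E_0$ with the following property. For each $E\geq E_0$ there is $L\in[L_0,E^{\eps/(2N)}]$ such that every projection $p\in\mc A(O_{1/(EL)})$ satisfies
\begin{align*}
\omega(p)\leq E^{-\eps}\qquad\Longrightarrow\qquad\Vert pQ_E\Vert\leq L^{-N}
\end{align*}
\end{df}

The point is that $N$ is arbitrary, whereas Prop. \ref{pp:short} gains only a fixed power of the size of the region.

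\begin{thm}\label{thm:R}
If $d\neq2$, every positive energy representation satisfies Condition R, and $E_0$ depends only on $d,\eps,N,L_0$.
\end{thm}

The proof is given in Subsec. \ref{sub:proofR}, after three lemmas.

\subsection{Spatial averages}

\begin{lm}\label{lm:tunnel}
Let $W$ be a self-adjoint contraction which preserves $\Dom(P)$ and has bounded commutator with $P$. Let $n\geq1$ and $\beta\geq1/n$. Suppose that
\begin{align*}
\Vert\ad_W^j(P)\Vert\leq A_jn^{-j}\quad(j\geq2)\qquad\qquad P\geq\beta\big(W-\tfrac18\big)
\end{align*}
Then for every $k\geq1$,
\begin{align*}
\big\Vert\idt_{\{W>1/4\}}\idt_{\{P\leq\beta/32\}}\big\Vert\leq Cn^{-k}
\end{align*}
where $C$ depends only on $k$ and the $A_j$.
\end{lm}

\begin{proof}
Write $F\in C_c^\infty(\Rbb^2)$ as $F(a,b)=\iint\widehat F(s,t)e^{\im(sa+tb)}dsdt$, and put
\begin{align*}
F[B]=\iint\widehat F(s,t)e^{\im sW}Be^{\im tW}dsdt
\end{align*}
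For $B=P$ this is defined on $\Dom(P)$, because $e^{\im tW}$ has norm $O(1+|t|)$ for the graph norm. We have
\begin{align*}
(\psi_1\otimes\psi_2)[P]=\psi_1(W)P\psi_2(W)\qquad\big((a-b)^jF\big)[P]=F[\ad_W^j(P)]
\end{align*}
Functions may be cut off outside $[-2,2]$ without changing these expressions. The function $(\chi(a)-\chi(b))^2$ is divisible by $(a-b)^2$. If $\psi_1,\psi_2$ have disjoint supports, then $\psi_1(a)\psi_2(b)$ is divisible by every power of $a-b$. Thus, for fixed smooth $\chi$ and such $\psi_1,\psi_2$,
\begin{align}\label{eq:doi}
\Vert[\chi(W),[\chi(W),P]]\Vert\leq Cn^{-2}\qquad\Vert\psi_1(W)P\psi_2(W)\Vert\leq Cn^{-2k-1}
\end{align}

Choose smooth functions $\chi_0,\dots,\chi_{2k}$ with values in $[0,1]$ which vanish on $(-\infty,\frac3{16}]$, equal $1$ on $[\frac14,\infty)$, and satisfy $\chi_{i+1}=1$ near $\supp\chi_i$. We also write $\chi_i$ for $\chi_i(W)$. Put $R=\idt_{\{P\leq\beta/32\}}$ and $b_i=\Vert\chi_iR\Vert^2$. For a unit vector $\xi\in R\mc H$,
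\begin{align*}
\frac\beta{16}\Vert\chi_i\xi\Vert^2\leq\bk{\chi_i\xi|P\chi_i\xi}=\mathrm{Re}\bk{\chi_i\xi|\chi_iP\xi}-\tfrac12\bk{\xi|[\chi_i,[\chi_i,P]]\xi}
\end{align*}
The first term on the right is at most $\beta b_i/32$, since $P\xi\in R\mc H$. The double commutator differs from $\chi_{i+1}[\chi_i,[\chi_i,P]]\chi_{i+1}$ by $\chi_i^2P(1-\chi_{i+1})$ plus its adjoint. By \eqref{eq:doi}, the second term is at most $Cn^{-2}b_{i+1}+Cn^{-2k-1}$. Taking the supremum over $\xi$ and using $\beta\geq1/n$, we get
\begin{align*}
b_i\leq Cn^{-1}b_{i+1}+Cn^{-2k}
\end{align*}
As $b_{2k}\leq1$, it follows that $b_0\leq Cn^{-2k}$.
\end{proof}

Fix smooth probability densities $F_0$ on $\Mbb$, supported in $O_{1/2}$, and $f$ on $\Sigma$, supported in $\{1\leq|a|\leq2\}$. For a function $g$ on $\Sigma$, write $g_n(a)=n^{-m}g(a/n)$. To a projection $q\in\mc A(O_{1/2})$ we associate
\begin{align}\label{eq:avg}
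z=\int_\Mbb F_0(b)\alpha_b(q)db\qquad z(g)=\int_\Sigma g(a)\alpha_a(z)da\qquad X_n=z(f_n)
\end{align}
Then $z\in\mc A(O_1)$ and $0\leq z,X_n\leq1$. The commutators of $z$ with $P,P_1,\dots,P_m$ have norm at most $C$. By locality, $X_n$ commutes with $X_{n'}$ when $n'>2n+2$.

\begin{lm}\label{lm:avg}
Let $d\neq2$, $2\leq n\leq n'$ and $W=X_n-X_{n'}$. Then
\begin{align*}
\Vert\ad_W^j(P)\Vert\leq C_jn^{-j}\quad(j\geq2)\qquad\qquad P\geq c(\log n')^{-2}\big(W-\tfrac18\big)
\end{align*}
\end{lm}

\begin{proof}
Step 1. Let $g\in C_c^\infty(\Sigma)$ be real, with $\Vert g\Vert_{L^1}\leq C$, $\Vert g\Vert_{L^\infty}\leq Cn^{-m}$ and $\Vert\nabla g\Vert_{L^1}\leq C/n$. Let $Z$ be $P$ or one of the $P\pm P_i$. We claim that
\begin{align}\label{eq:nested}
\Vert\ad_{z(g)}^j(Z)\Vert\leq C_jn^{-j}\qquad(j\geq2)
\end{align}
The first commutator is an integral $\int y(a_1)da_1$, where $y(a_1)$ is localized in $O_2+a_1$. If $d\geq3$, take $y(a)=g(a)\alpha_a([z,Z])$, so that $\int\Vert y\Vert\leq C$. If $d=1$, move the derivative onto $g$, so that $\int\Vert y\Vert\leq C/n$.

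The nested commutator $[\alpha_{a_j}(z),[\dots,[\alpha_{a_2}(z),y(a_1)]]]$ vanishes unless each $a_i$ with $i\geq2$ is within distance $3$ of an earlier one. So each further integration contributes a factor $C_jn^{-m}$. This proves \eqref{eq:nested}, since $m(j-1)\geq j$ when $m,j\geq2$. The choice $g=f_n-f_{n'}$ gives the first assertion.

Step 2. Put $g^i(a)=a_if(a)$. Then $\nu\partial_\nu f_\nu=-\nu\sum_i\partial_i(g^i_\nu)$. Hence, up to the sign convention for $P_i$,
\begin{align*}
\nu\partial_\nu X_\nu=\nu\sum_i\im[P_i,z(g^i_\nu)]
\end{align*}
Write $2P_i=(P+P_i)-(P-P_i)$, and apply Lem. \ref{lm:pos} to both terms with $s=\nu/t$. By \eqref{eq:nested} with $j=2$, for every $t>0$ we have
\begin{align*}
\pm\nu\partial_\nu X_\nu\leq C(tP+t^{-1})
\end{align*}
Integration from $n$ to $n'$ gives $W\leq C(\log n')(tP+t^{-1})$. Now take $t=8C\log n'$.
\end{proof}

\begin{lm}\label{lm:spread}
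Let $p\in\mc A(O_{1/4})$ be a projection with $\omega(p)\leq\delta<1$. There is a projection $q\in\mc A(O_{1/2})$ with $\omega(q)\leq\delta^{1/2}$ whose averages \eqref{eq:avg} satisfy
\begin{align*}
\Vert(1-X_n)e^{-nP}p\Vert\leq\delta^{c/n^d}\qquad(n\geq1)
\end{align*}
\end{lm}

\begin{proof}
Choose a basis $e_1,\dots,e_d$ of future timelike vectors whose sum is the unit time vector. If $d=1$, take $e_1=1$. The corresponding generators are positive and have sum $P$. Fix a cube $T\subset\Rbb^d$ centered at $0$ such that $t\cdot e=\sum t_\mu e_\mu$ lies in $O_{1/4}$ for $t\in T$. Let $y\in\mc A(O_{1/2})$ be the mean of $\alpha_{t\cdot e}(p)$ over $T$, and put $q=\idt_{\{y>\delta^{1/2}\}}$. Since $\omega(y)\leq\delta$, we have $\omega(q)\leq\delta^{1/2}$.

For unit vectors $\zeta,\eta$, consider
\begin{align*}
\Phi(t)=\bk{\zeta|(1-q)U(t\cdot e)p\eta}
\end{align*}
It extends to a function bounded by $1$ and holomorphic on the product of $d$ upper half planes, continuous up to the boundary. We have
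\begin{align*}
|\Phi(t)|^2\leq\bk{(1-q)\zeta|\alpha_{t\cdot e}(p)(1-q)\zeta}
\end{align*}
so the mean of $|\Phi|^2$ over $T$ is at most $\delta^{1/2}$. By Jensen's inequality, the mean of $\log|\Phi|$ over $T$ is at most $\frac14\log\delta$.

The function $\log|\Phi|\leq0$ is dominated by the iterated Poisson integral of its boundary values. At a point $(t_\mu+\im n)_\mu$ with $|t_\mu|\leq Cn$, the Poisson kernel is at least $cn^{-d}$ on $T$. Hence $|\Phi|\leq\delta^{c/n^d}$ at that point. In other words,
\begin{align*}
\Vert(1-q)U(a)e^{-nP}p\Vert\leq\delta^{c/n^d}\qquad(a\in O_{3n})
\end{align*}
This suffices, because $1-X_n$ is an average of operators $U(-a)(1-q)U(a)$ with $a\in O_{3n}$.
\end{proof}

\subsection{Proof of Thm. \ref{thm:R}}\label{sub:proofR}

\begin{proof}
Fix $\eps>0$. For large $E$, put
\begin{align*}
\ell=\log E\qquad L=4\ell^4\qquad\lambda=\frac1{E\ell^4}
\end{align*}
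Call a quantity \textbf{negligible} if it is at most $C_k\ell^{-k}$ for every $k$. Let $p_0\in\mc A(O_{\lambda/4})$ be a projection with $\omega(p_0)\leq E^{-\eps}$. It suffices to prove that $\Vert p_0Q_E\Vert$ is negligible.

We rescale. Put $p=\alpha_{\delta_\lambda}^{-1}(p_0)\in\mc A(O_{1/4})$, and write $\widehat\zeta=U(\delta_\lambda)^*\zeta$ for any vector $\zeta$. By \eqref{eq:band},
\begin{align}\label{eq:lowP}
\Vert P^k\widehat\zeta\Vert=\lambda^k\Vert P^k\zeta\Vert\leq C_k\ell^{-4k}\Vert\zeta\Vert\qquad(\zeta\in Q_{2E}\mc H)
\end{align}
Apply Lem. \ref{lm:spread} to $p$ with $\delta=E^{-\eps}$. Put
\begin{align*}
n_1=\ell^{1/(2d)}\qquad n_2=\ell^3\qquad n_3=E^6/\lambda\qquad Y_i=X_{n_i}
\end{align*}
For large $E$, the operators $Y_1,Y_2,Y_3$ commute.

Step 1. We show that $\Vert\idt_{\{Y_1>3/4\}}\widehat\zeta\Vert$ is negligible for unit vectors $\zeta\in Q_{2E}\mc H$. By commutativity,
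\begin{align}\label{eq:three}
\idt_{\{Y_1>3/4\}}\leq\idt_{\{Y_1-Y_2>1/4\}}+\idt_{\{Y_2-Y_3>1/4\}}+\idt_{\{Y_3>1/4\}}
\end{align}
For $i=1,2$, let $\beta_i=c(\log n_{i+1})^{-2}$ be the constant from Lem. \ref{lm:avg}. Thus $\beta_1$ is of order $(\log\ell)^{-2}$, and $\beta_2$ is of order $\ell^{-2}$. For large $E$ we have $\beta_i\geq1/n_i$ and $\beta_i/32\geq\ell^{-3}$. By Lem. \ref{lm:tunnel},
\begin{align*}
\big\Vert\idt_{\{Y_i-Y_{i+1}>1/4\}}\idt_{\{P\leq\ell^{-3}\}}\big\Vert
\end{align*}
is negligible. By \eqref{eq:lowP}, so is $\Vert\idt_{\{P>\ell^{-3}\}}\widehat\zeta\Vert$. This handles the first two terms of \eqref{eq:three}.

For the third, note that $\alpha_{\delta_\lambda}(Y_3)$ is an average of positive contractions with vacuum expectation at most $E^{-\eps/2}$. Each is localized in some $O_\lambda+a$ with $a\in\Sigma$ and $|a|\geq E^6$. The base of this double cone is a cap of radius at most $CE^{-12}$ in $\Sbb^m$. So a rotation of $\Sbb^m$ moves it into $O_{CE^{-12}}$. Rotations commute with $H$, and Prop. \ref{pp:short} gives
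\begin{align*}
\Vert\idt_{\{Y_3>1/4\}}\widehat\zeta\Vert^2\leq4\bk{\widehat\zeta|Y_3\widehat\zeta}\leq4E^{-\eps/2}+CE^{-1}
\end{align*}
This is negligible as well.

Step 2. By Lem. \ref{lm:spread},
\begin{align*}
\Vert pe^{-n_1P}\idt_{\{Y_1\leq3/4\}}\Vert\leq4\Vert(1-Y_1)e^{-n_1P}p\Vert\leq4e^{-c\eps\sqrt\ell}
\end{align*}
Together with Step 1, this shows that $\Vert pe^{-n_1P}\widehat\zeta\Vert$ is negligible for unit vectors $\zeta\in Q_{2E}\mc H$.

Step 3. Fix $k$. Let $\xi\in Q_E\mc H$ be a unit vector, and put $\zeta=\sum_{j<k}(\lambda n_1P)^j\xi/j!$. By \eqref{eq:band}, for large $E$ we have $\zeta\in Q_{2E}\mc H$ and $\Vert\zeta\Vert\leq2$. For $t\geq0$ one has $0\leq1-e^{-t}\sum_{j<k}t^j/j!\leq t^k$. Hence, by \eqref{eq:lowP},
\begin{align*}
\Vert\widehat\xi-e^{-n_1P}\widehat\zeta\Vert\leq\Vert(n_1P)^k\widehat\xi\Vert\leq C_k\ell^{-3k}
\end{align*}
By Step 2, $\Vert p_0\xi\Vert=\Vert p\widehat\xi\Vert\leq C_k\ell^{-k}$.
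\end{proof}

\subsection{Dimension two}

Let $d=2$, and use the coordinates $a^0\pm a^1=\tan(\theta^\pm/2)$. Then $O_1=I\times I$, where $I=(-\frac\pi2,\frac\pi2)$.

\begin{df}\label{df:stress}
We say that $\mc A$ has a \textbf{stress tensor} if $\mc H_0$ carries two commuting unitary positive energy representations of the Virasoro algebra with the following properties. Their M\"obius parts generate $U$, and their smeared fields $T^\pm(f)$ are affiliated with $\mc A(I^+\times I^-)$ whenever $\supp f\subset I^\pm$.
\end{df}

This holds for the diffeomorphism covariant nets of \cite{KL04}. Put $T=T^++T^-$, normalized so that $H=T(1)$ and $P=T(1+\cos\theta)$. We use the quantum energy inequality of \cite{FeH05}: if $f\geq0$ is smooth, then $T(f)$ is bounded below.

\begin{thm}\label{thm:R2}
If $\mc A$ has a stress tensor and $H$ has compact resolvent, then the vacuum representation satisfies Condition R.
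\end{thm}

\begin{proof}
Step 1. Choose a smooth function $0\leq g\leq1$, supported in the complementary interval $I'$ and equal to $1$ near $\theta=\pi$. Put $\check g(\theta)=g(\pi-\theta)$. Then $T(g)$ is affiliated with $\mc M'$, and $T(\check g)$ with $\mc M$.

The Bisognano-Wichmann identity for quasi-primary fields of weight two \cite[App. B]{CKLW18} gives $T(g)\Omega=\Delta^{1/2}T(\check g)\Omega=JT(\check g)\Omega$. So $JT(g)J$ and $T(\check g)$ agree on $\mc M'\Omega$. This space contains a core for $H$ \cite[Lem. 7.2]{CKLW18}, and hence a core for $T(\check g)$ by the linear energy bound. Therefore
\begin{align}\label{eq:JTJ}
JT(g)J=T(\check g)
\end{align}

Step 2. Let $\xi\in\mc H_0^\infty$ be a unit vector. Let $\xi'$ and $\xi''$ be the vectors in the natural cone of $\mc M$ which induce the same states as $\xi$ on $\mc M$ and on $\mc M'$, respectively.

The natural cone of $M_2(\mc M)$ in $M_2(\mc H_0)$ is the closure of $\{(\sigma(x_{ij})):(x_{ij})\geq0\}$. By Lem. \ref{lm:sigma}-(b), it is preserved by $e^{-tH}$. The self-adjoint vector $\Xi=\left(\begin{smallmatrix}0&\xi\\J\xi&0\end{smallmatrix}\right)$ is the difference $\Xi_+-\Xi_-$ of two orthogonal vectors of this cone, and $\Xi_++\Xi_-=\mathrm{diag}(\xi',\xi'')$. Since $\bk{\Xi_+|e^{-tH}\Xi_-}\geq0$, the expectation of $(1-e^{-tH})/t$ in $\Xi_++\Xi_-$ is at most its expectation in $\Xi$. Letting $t\to0$ gives the Beurling-Deny inequality
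\begin{align}\label{eq:BD}
\bk{\xi'|H\xi'}+\bk{\xi''|H\xi''}\leq2\bk{\xi|H\xi}
\end{align}
in the sense of quadratic forms.

Step 3. As $1-g-\check g\geq0$, we have $H\geq T(g)+T(\check g)-C$ on $\mc H_0^\infty$. By lower semicontinuity, this extends to the form domain of $H$. Using \eqref{eq:JTJ} and $J\xi''=\xi''$, we get $\bk{\xi''|H\xi''}\geq2\bk{\xi|T(g)\xi}-C$. Since $1-g\leq C(1+\cos\theta)$, \eqref{eq:BD} now gives
\begin{align*}
\bk{\xi'|H\xi'}\leq2\bk{\xi|T(1-g)\xi}+C\leq C\bk{\xi|P\xi}+C
\end{align*}
Thus the vectors $\xi'$ arising from $\xi$ with $\bk{\xi|P\xi}\leq2$ lie in a fixed compact set.

If $p\in\mc M$ is a projection and $\omega(p)\to0$, then $p\to0$ strongly. So $\Vert p\xi\Vert=\Vert p\xi'\Vert\to0$, uniformly for these $\xi$. They include $U(\delta_{1/E})^*\zeta$ for every unit vector $\zeta\in Q_E\mc H_0$, because $P\leq2H$. Hence Condition R holds with $L=\max(L_0,1)$.
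\end{proof}

\section{A quantitative Reeh-Schlieder theorem}\label{sec:RS}

Let $\Hom_\lambda$ be the space of bounded operators $\mc H_0\to\mc H$ which intertwine the actions of $\mc A(O_\lambda)$. In the vacuum representation, it is $\mc A(O_\lambda)'$.

\begin{lm}\label{lm:dual}
Let $\xi\in\mc H$ be a unit vector, and let $R\geq1$. Suppose that $\Vert p\xi\Vert\leq\gamma$ for every projection $p\in\mc A(O_\lambda)$ with $\omega(p)\leq1/R$. Then there is $u\in\Hom_\lambda$ with
\begin{align*}
\Vert u\Vert\leq R\qquad\Vert\xi-u\Omega\Vert\leq\gamma+R^{-1/2}
\end{align*}
\end{lm}

\begin{proof}
The set $\mc C=\{u\Omega:u\in\Hom_\lambda,\Vert u\Vert\leq R\}$ is convex and weakly compact. Assume $\xi\notin\mc C$. There is a unit vector $\eta$ such that
\begin{align}\label{eq:dist}
0<\mathrm{dist}(\xi,\mc C)=\mathrm{Re}\bk{\eta|\xi}-\sup_{\zeta\in\mc C}\mathrm{Re}\bk{\eta|\zeta}
\end{align}
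Let $\omega_\eta$ be the state induced by $\eta$ on $\mc A(O_\lambda)$, and let $\eta_0\in\mc H_0$ represent it in the natural cone. The map $x\eta_0\mapsto x\eta$ extends to a partial isometry $u_0\in\Hom_\lambda$ with $\bk{\eta|u_0\Omega}=\bk{\eta_0|\Omega}$. By \eqref{eq:dist}, $\bk{\eta_0|\Omega}\leq1/R$.

Let $p$ be the support of the positive part of $\omega_\eta-\omega$. The Powers-St\o rmer inequality \cite{Haa75} gives
\begin{align*}
2-2\bk{\eta_0|\Omega}=\Vert\eta_0-\Omega\Vert^2\leq\Vert\omega_\eta-\omega\Vert=2\omega_\eta(p)-2\omega(p)
\end{align*}
Thus $\omega_\eta(1-p)+\omega(p)\leq1/R$. Therefore
\begin{equation*}
\mathrm{dist}(\xi,\mc C)\leq|\bk{\eta|\xi}|\leq\Vert p\xi\Vert+\Vert(1-p)\eta\Vert\leq\gamma+R^{-1/2}\qedhere
\end{equation*}
\end{proof}

\begin{thm}\label{thm:RS}
Suppose that $\pi$ satisfies Condition R. Let $N,\eps>0$ and $E\geq1$. Every $\xi\in Q_E\mc H$ can be written as $\xi=\sum_ju_j\Omega$, where $u_j\in\Hom_{\lambda_j}$, $0<\lambda_j\leq1/E$, and
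\begin{align}\label{eq:cost}
\sum_j(E\lambda_j)^{-N}\Vert u_j\Vert\leq CE^\eps\Vert\xi\Vert
\end{align}
\end{thm}

\begin{proof}
We may assume $\eps\leq1$. Put $s=N+1$. We use Condition R with parameters $\eps/2$, $s+1$ and $L_0$, where $L_0\geq1$ will be chosen depending only on $d,s$. Enlarging $C$ if necessary, we may assume $E\geq E_0$.

Put $E_i=2^iE$, $R_0=Q_E$, and $R_i=Q_{E_i}-Q_{E_{i-1}}$ for $i\geq1$. Define
\begin{align*}
\Vert\zeta\Vert_*=\sum_{i\geq0}2^{is}\Vert R_i\zeta\Vert
\end{align*}
We call the left side of \eqref{eq:cost} the \textbf{cost} of the series $\sum_ju_j\Omega$.

Step 1. Let $\zeta\in R_i\mc H$ be a unit vector. Let $L$ be given by Condition R at energy $E_i$, so that $L^{s+1}\leq E_i^{\eps/4}$. Put $\lambda=1/(E_iL)$. By Lem. \ref{lm:dual}, there is $u\in\Hom_\lambda$ with
\begin{align*}
\Vert u\Vert\leq E_i^{\eps/2}\qquad\Vert\zeta-u\Omega\Vert\leq2L^{-s-1}
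\end{align*}
There is $c_0>0$ such that the flow of $H$ moves $O_{\lambda/2}$ within $O_\lambda$ for times $|t|\leq c_0\lambda$, whenever $\lambda\leq1$. Fix a smooth probability density $\chi$ supported in $[-c_0,c_0]$, and put $\widehat\chi(r)=\int\chi(t)e^{\im tr}dt$. Then
\begin{align*}
\widetilde u=\int\chi(t)e^{\im\lambda tH}ue^{-\im\lambda tH}dt
\end{align*}
belongs to $\Hom_{\lambda/2}$. The cost of $\widetilde u\Omega$ is at most
\begin{align*}
(2^{i+1}L)^NE_i^{\eps/2}\leq2^NE^\eps\,2^{is}
\end{align*}
The remainder is
\begin{align*}
\zeta-\widetilde u\Omega=(1-\widehat\chi(\lambda H))\zeta+\widehat\chi(\lambda H)(\zeta-u\Omega)
\end{align*}
The first term has $\Vert\cdot\Vert_*$ at most $C2^{is}/L$. Since $\widehat\chi$ decays rapidly, we have $\Vert\widehat\chi(\lambda H)\eta\Vert_*\leq C(E\lambda)^{-s}\Vert\eta\Vert$ for all $\eta$. So the second term has $\Vert\cdot\Vert_*$ at most $C(2^iL)^sL^{-s-1}$. For large $L_0$, we conclude that
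\begin{align*}
\Vert\zeta-\widetilde u\Omega\Vert_*\leq\tfrac12\,2^{is}
\end{align*}

Step 2. Let $\Vert\zeta\Vert_*<\infty$, and apply Step 1 to each $R_i\zeta$. This writes $\zeta$ as a series of cost at most $2^NE^\eps\Vert\zeta\Vert_*$, plus a remainder $\zeta'$ with $\Vert\zeta'\Vert_*\leq\frac12\Vert\zeta\Vert_*$. Start from $\zeta=\xi$, for which $\Vert\xi\Vert_*=\Vert\xi\Vert$, and iterate.
\end{proof}

\section{Construction of the fields}\label{sec:fields}

In this section, $\pi$ satisfies Condition R.

\subsection{Jets of functionals}

\begin{df}
Let $\rho$ be a linear functional on $\mc M$, and let $N>0$. A vector $w\in\Pi_N\mc H_0$ is an \textbf{$N$-jet} of $\rho$ if for every $x\in\mc M^\infty$,
\begin{align*}
\rho(x_\lambda)=\bk{w|\lambda^H\sigma(x)}+O(\lambda^N)\qquad(\lambda\to0)
\end{align*}
\end{df}

\begin{lm}\label{lm:unique}
A functional has at most one $N$-jet. If $w$ is its $N$-jet and $N'<N$, then $\Pi_{N'}w$ is its $N'$-jet.
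\end{lm}

\begin{proof}
The second statement is clear. For the first, let $w$ be an $N$-jet of $0$, and let $x\in\mc M^\infty$. The complex measure $d\nu(E)=d\bk{w|Q_E\sigma(x)}$ is concentrated on $[0,N)$, and $\int e^{-tE}d\nu=O(e^{-Nt})$ as $t\to\infty$. So the function
\begin{align*}
\int\frac{d\nu(E)}{E-z}=\int_0^\infty e^{tz}\int e^{-tE}d\nu(E)\,dt\qquad(\mathrm{Re}\,z<0)
\end{align*}
extends holomorphically to $\mathrm{Re}\,z<N$. By Stieltjes inversion, $\nu=0$. Thus $w$ is orthogonal to the dense space $\sigma(\mc M^\infty)$.
\end{proof}

\begin{pp}\label{pp:jet}
Let $N,\eps>0$ and $E\geq1$, and let $\xi,\eta\in Q_E\mc H$ be unit vectors. There is $w\in\Pi_N\mc H_0$ such that $\Vert w\Vert\leq CE^{N+\eps}$ and
\begin{align*}
\big|\bk{\eta|x_\lambda\xi}-\bk{w|\lambda^H\sigma(x)}\big|\leq C\lambda^NE^{N+\eps}\Vert x\Vert\qquad(x\in\mc M,\ 0<\lambda\leq1)
\end{align*}
\end{pp}

\begin{proof}
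First let $u_i\in\Hom_{\mu_i}$ with $\mu_i\leq1/E$, for $i=1,2$. Put $\mu=\min(\mu_1,\mu_2)$, and consider $\rho(y)=\bk{u_1\Omega|yu_2\Omega}$. The operator $u=U(\delta_\mu)^*u_2^*u_1U(\delta_\mu)$ lies in $\mc M'$. So $w_0=\Delta^{-1/4}u\Omega$ has norm at most $\Vert u_1\Vert\Vert u_2\Vert$. For $\lambda\leq\mu$, Lem. \ref{lm:sigma}-(b) gives
\begin{align*}
\rho(x_\lambda)=\bk{u\Omega|x_{\lambda/\mu}\Omega}=\bk{w_0|(\lambda/\mu)^H\sigma(x)}
\end{align*}
Put $w=\mu^{-H}\Pi_Nw_0$. Then $\Vert w\Vert\leq\mu^{-N}\Vert u_1\Vert\Vert u_2\Vert$, and
\begin{align*}
\big|\rho(x_\lambda)-\bk{w|\lambda^H\sigma(x)}\big|\leq2(\lambda/\mu)^N\Vert u_1\Vert\Vert u_2\Vert\Vert x\Vert
\end{align*}
For $\lambda\leq\mu$ this follows from the previous formula. For $\lambda>\mu$, each of the two terms on the left is at most half of the right side.

Now decompose $\eta$ and $\xi$ by Thm. \ref{thm:RS}, with $\eps/2$ in place of $\eps$. Sum the above estimates over all pairs of terms, using $\mu^{-N}\leq E^N(E\mu_1)^{-N}(E\mu_2)^{-N}$.
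\end{proof}

Let $\xi,\eta\in\mc H^\infty$. Decomposing them into dyadic spectral components of $H$, we see that $\bk{\eta|\cdot\,\xi}$ has an $N$-jet $w_N(\eta,\xi)$, and that
\begin{align}\label{eq:sob}
\Vert w_N(\eta,\xi)\Vert\leq C\Vert\eta\Vert_s\Vert\xi\Vert_s\qquad(s>N)
\end{align}

\subsection{The pointlike fields}

\begin{df}\label{df:field}
For $v\in V$, choose $N$ with $v\in\Pi_N\mc H_0$, and define
\begin{align*}
\bk{\eta|\phi^\pi(v)\xi}=\bk{w_N(\eta,\xi)|v}\qquad(\xi,\eta\in\mc H^\infty)
\end{align*}
By Lem. \ref{lm:unique}, this is a sesquilinear form independent of $N$. In the vacuum representation we write $\phi(v)$.
\end{df}

\begin{pp}\label{pp:alg}
The following identities of forms hold for $v\in V$.
\begin{enumerate}[label=(\alph*)]
\item $\phi^\pi(\Omega)=1$ and $\phi^\pi(v)^*=\phi^\pi(Jv)$.
\item $[Z,\phi^\pi(v)]=\phi^\pi(\kappa(Z)v)$ for $Z\in\fk g$.
\item $[u,\phi^\pi(v)]=0$ if $u\in\pi(\mc A(O_\mu))'$ for some $\mu>0$ and both $u,u^*$ preserve $\mc H^\infty$.
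\item $\bk{\eta|\phi(v)\Omega}=\bk{\Delta^{-1/4}\eta|v}$ for $\eta\in\mc H_0^\infty\cap\Dom(\Delta^{-1/4})$.
\end{enumerate}
\end{pp}

\begin{proof}
Put $\rho=\bk{\eta|\cdot\,\xi}$. We identify jets and use Lem. \ref{lm:unique}.

(a) For the first identity, take $x=1$ in the definition of a jet. For the second, note that if $w$ is the $N$-jet of $\rho$, then $Jw$ is the $N$-jet of $y\mapsto\overline{\rho(y^*)}$.

(b) We may assume that $Z$ is homogeneous under dilations, so that $[Z,x_\lambda]=\lambda^j[Z,x]_\lambda$ with $j\geq-1$. Let $w$ be the $(N+1)$-jet of $\rho$. For $x\in\mc M^\infty$, Lem. \ref{lm:sigma} gives
\begin{align*}
\bk{Z\eta|x_\lambda\xi}-\bk{\eta|x_\lambda Z\xi}&=\bk{w|\sigma([Z,x_\lambda])}+O(\lambda^N)\\
&=\bk{\kappa(Z)^*w|\lambda^H\sigma(x)}+O(\lambda^N)
\end{align*}
Hence $w_N(Z\eta,\xi)-w_N(\eta,Z\xi)=\Pi_N\kappa(Z)^*w$. Pair this with $v\in\Pi_N\mc H_0$, and note that $\kappa(Z)v\in\Pi_{N+1}\mc H_0$.

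(c) The functionals $\bk{u^*\eta|\cdot\,\xi}$ and $\bk{\eta|\cdot\,u\xi}$ agree on $\mc A(O_\mu)$.

(d) We have $\bk{\eta|x_\lambda\Omega}=\bk{\Delta^{-1/4}\eta|\lambda^H\sigma(x)}$. So $w_N(\eta,\Omega)=\Pi_N\Delta^{-1/4}\eta$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[\textbf{Proof of Thm. \ref{main} and \ref{main2}}]
By Thm. \ref{thm:R} and \ref{thm:R2}, Condition R holds in all representations under consideration. Parts (a) and (b), and their versions in $\pi$, follow from Prop. \ref{pp:jet} and Def. \ref{df:field}. For (a), apply the proposition with $N=h+\eps/2$ and with $\eps/2$ in place of $\eps$.

Step 1. Covariance. Let $\fk p\subset\fk g$ be the Lie algebra of the stabilizer of the origin. It is spanned by elements with $[\im D,Z]=0$ or $[\im D,Z]=-Z$. By \eqref{eq:cayley}, $\kappa(Z)$ does not raise the energy for $Z\in\fk p$. So it is a bounded operator on $Q_h\mc H_0$, and Prop. \ref{pp:alg}-(b) integrates to
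\begin{align}\label{eq:stab}
e^{\im tZ}\phi^\pi(v)e^{-\im tZ}=\phi^\pi(e^{\im t\kappa(Z)}v)\qquad(Z\in\fk p)
\end{align}
In particular, dilations act by $v\mapsto\lambda^Hv$.

The Lorentz algebra is mapped by $\kappa$ into the complexified rotation algebra of $\Sbb^{d-1}$. For $d\geq3$, this holds because the two are the derived algebras of the centralizers of $D$ and $H$. For $d=2$, apply \eqref{eq:cayley} to each light ray. Rotation generators are bounded on $Q_h\mc H_0$, so only finitely many irreducible types occur there. Hence each $v$ lies in a finite Lorentz multiplet.

Finally, let $f$ have compact support, and let $g$ be the endpoint of a path from the identity which keeps $\supp f$ inside $\Mbb$. Write $g\tau_a=\tau_{ga}s(g,a)$ with $s(g,a)$ fixing the origin. By \eqref{eq:stab}, $U(g)\phi^\pi(f)U(g)^*=\phi^\pi(f^g)$ for a $Q_h\mc H_0$-valued test function $f^g$ supported in $g(\supp f)$.

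Step 2. Smearing. Fix an integer $s>h$. The element $U(a)^*HU(a)$ of $\fk g$ depends polynomially on $a$. So $U(a)$ has polynomial growth for $\Vert\cdot\Vert_s$. By \eqref{eq:sob}, there is a Schwartz seminorm $|\cdot|$ with
\begin{align*}
|\bk{\eta|\phi^\pi(f)\xi}|\leq|f|\,\Vert\eta\Vert_s\Vert\xi\Vert_s
\end{align*}
Split $U(a)^*HU(a)$ into a translation generator and an element of $\fk p$. Integrate by parts in the first, and use Prop. \ref{pp:alg}-(b) for the second. This gives $[H,\phi^\pi(f)]=\phi^\pi(\Lambda f)$, where $\Lambda$ is a continuous operator on the $Q_h\mc H_0$-valued Schwartz space. Therefore, for every $k$,
\begin{align*}
|\bk{(1+H)^k\eta|\phi^\pi(f)\xi}|\leq\sum_{j\leq k}\binom kj|\Lambda^jf|\,\Vert\eta\Vert_s\Vert\xi\Vert_{s+k}
\end{align*}
Thus $\phi^\pi(f)\xi$ is a vector of $\mc H^\infty$, depending continuously on $f$ and $\xi$. In particular, the fields are tempered. By Prop. \ref{pp:alg}-(a), $\phi^\pi(f)^*\supset\phi^\pi(Jf)$, so they are closable.

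Step 3. Affiliation and locality. Let $\supp f\subset O$ and $u\in\pi(\mc A(O))'$. Put $u_F=\int F(g)U(g)uU(g)^*dg$, where $F$ is a smooth probability density supported near the identity. Both $u_F$ and $u_F^*$ preserve $\mc H^\infty$. If $\supp F$ and $\mu$ are small, then $u_F$ commutes with $\pi(\mc A(O_\mu+a))$ for all $a\in\supp f$. By Prop. \ref{pp:alg}-(c), $u_F$ commutes with $\phi^\pi(f)$, and hence with its closure.

As $F$ concentrates at the identity, $u_F\to u$ strongly. So $u\overline{\phi^\pi(f)}\subset\overline{\phi^\pi(f)}u$. Thus $\overline{\phi^\pi(f)}$ is affiliated with $\pi(\mc A(O))$. Fields supported in spacelike separated double cones therefore commute strongly, and hence commute on $\mc H^\infty$. A partition of unity gives locality for general test functions.

For $d\neq2$, apply this to the direct sum of the vacuum representation and $\pi$. Its fields are $\phi(f)\oplus\phi^\pi(f)$. Their closures are affiliated with $\{x\oplus\pi(x):x\in\mc A(O)\}$, which proves (e).

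Step 4. Injectivity and cyclicity. Let $\mc N$ be the $*$-algebra of smooth elements of $\mc A(O_1')$. By the Reeh-Schlieder theorem and mollification, $\mc N\Omega$ is dense. It lies in $\mc H_0^\infty\cap\Dom(\Delta^{-1/4})$ and is invariant under $\Delta^{\im t}$. So it is a core for $\Delta^{-1/4}$, and $\Delta^{-1/4}\mc N\Omega$ is dense. By Prop. \ref{pp:alg}-(d), $\phi$ is injective.

Let $\mc K$ be the closed span of the $\phi(f)\Omega$ with $\supp f\subset O_1$. If $\eta\perp\mc K$ and $\supp f\subset O_{1/2}$, then $\bk{\eta|U(a)\phi(f)\Omega}$ vanishes for small $a$. By the spectrum condition, it vanishes for all $a$. So $\mc K$ contains $\phi(f)\Omega$ for every compactly supported $f$. By Step 1, $\mc K$ is invariant under a neighborhood of the identity, and hence under $G$.

The projection $e$ onto $\mc K^\perp$ therefore commutes with $H$ and $\Delta$. For $u\in\mc N$, the vector $\eta=eu\Omega$ lies in $\mc H_0^\infty\cap\Dom(\Delta^{-1/4})$. Letting test functions concentrate at the origin, we get $\bk{\eta|\phi(v)\Omega}=0$ for all $v$. By Prop. \ref{pp:alg}-(d), $\eta=0$. Hence $e=0$. This completes the proof of (c).

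Step 5. Generation. Let $\mc B\subset\mc M$ be the von Neumann algebra generated by the $\overline{\phi(f)}$ with $\supp f\subset O_1$. By Step 1, it is invariant under the modular group of $\mc M$. By Step 4, $\Omega$ is cyclic for it. Takesaki's theorem \cite{Tak72} gives $\mc B=\mc M$. Every bounded double cone is obtained from $O_1$ by a dilation and a Poincar\'e transformation. This proves (d).
\end{proof}

\section{Applications of Thm. \ref{main}}\label{sec:app}

\subsection{M\"obius vertex algebras}

\begin{co}\label{co:va}
Let $\mc A$ be a M\"obius covariant net on $\Sbb^1$ with finite-dimensional $L_0$-eigenspaces. Its space $V$ of finite energy vectors is a unitary M\"obius vertex algebra which is energy-bounded and strongly local, and whose smeared vertex operators generate $\mc A$.
\end{co}

\begin{proof}
Here $H=L_0$. By \eqref{eq:cayley}, $\kappa(P)$ and $\kappa(K)$ are nonzero multiples of $L_{-1}$ and $L_1$. Let $v$ be quasi-primary of weight $h$. By \eqref{eq:stab}, the map $\theta\mapsto e^{\im\theta H}\phi(v)e^{-\im\theta H}$ is a M\"obius covariant field of dimension $h$ on $\Sbb^1$. Its Fourier modes $v_n$ shift $H$ by $-n$. So Thm. \ref{main}-(a) gives
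\begin{align*}
\Vert v_n\xi\Vert\leq C(1+|n|)^{h+\eps}\Vert v\Vert\,\Vert\xi\Vert_{h+\eps}
\end{align*}
By Prop. \ref{pp:alg}-(b), every other $\phi(v)$ is a linear combination of derivatives of these fields. Hence they are mutually local and generate $\mc A$, and $\Omega$ is cyclic for them.

For energy-bounded fields, Wightman locality implies vertex algebra locality \cite[Prop. A.1]{CKLW18}. Therefore these fields generate a unitary M\"obius vertex algebra on the span of the monomials in their modes applied to $\Omega$; see \cite[Sec. 3]{RTT22}. This span is graded and dense, so it equals $V$. Strong locality follows from Thm. \ref{main}-(d).
\end{proof}

\subsection{Structure constants}

\begin{co}\label{co:ope}
Let $d\neq2$ and $h\geq0$. There is a constant $C(d,h)$ such that, for every conformally covariant net and all unit vectors $v_1,v_2,v_3\in Q_h\mc H_0$,
\begin{align*}
|\bk{v_3|\phi(v_1)v_2}|\leq C(d,h)
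\end{align*}
\end{co}

\begin{proof}
Take $\eps=1$ and $E=\max(h,1)$ in Thm. \ref{main}-(a).
\end{proof}

\subsection{Extensions}

\begin{co}\label{co:ext}
Let $d\neq2$, and let $\mc A$ be a $G$-covariant subnet of a conformally covariant net $\mc B$, of any index. Let $\pi$ be the representation of $\mc A$ on the vacuum space of $\mc B$. Then $V_{\mc A}\subset V_{\mc B}$, and
\begin{align*}
\phi_{\mc B}(v)=\phi_{\mc A}^\pi(v)\qquad(v\in V_{\mc A})
\end{align*}
In particular, these fields restrict to those of $\mc A$ on its vacuum space, and they generate the subnet $\mc A$.
\end{co}

\begin{proof}
The projection $e$ onto the vacuum space of $\mc A$ commutes with $U(G)$. By the Bisognano-Wichmann theorem, $\sigma_{\mc A}$ is the restriction of $\sigma_{\mc B}$. So if $w$ is the $N$-jet of a functional on $\mc B(O_1)$, then $ew$ is the $N$-jet of its restriction to $\mc A(O_1)$. This proves the formula. The last statement follows from Thm. \ref{main}-(d),(e).
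\end{proof}

\end{document}
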